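\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\nd}{\nabla_{\!\delta}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{\textbf{Sharp Weyl asymptotics for singular Schr\"odinger operators on Lipschitz domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $-\Delta+(b^2-\frac14)\operatorname{dist}(x,\partial\Omega)^{-2}+V$ on a bounded Lipschitz set $\Omega\subset\R^d$. We prove Weyl's law for the eigenvalue counting function with remainder $O(\lambda^{(d-1)/2})$, and two-term asymptotics for the Riesz means of every positive order. If the periodic billiard trajectories form a null set, the two-term formula holds for the counting function itself. The results on the counting function appear to be new even for the Dirichlet Laplacian.

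\medskip\noindent\textbf{Mathematics Subject Classification 2020.} Primary 35P20.

\noindent\textbf{Keywords.} Schr\"odinger operator, Weyl's law, Lipschitz domain, Hardy inequality.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be open and bounded with Lipschitz boundary, and put $\delta(x)=\operatorname{dist}(x,\partial\Omega)$. This paper concerns the eigenvalues of
\[
H=-\Delta+\frac{b(x)^2-1/4}{\delta(x)^2}+V(x)\qquad\text{in }L^2(\Omega).
\]
For $C^1$ boundaries and $\inf b>0$, Frank and Larson \cite{FL} found two terms in the asymptotics of the sum of the eigenvalues, and they left the Lipschitz case open. We treat that case, and we pass from the sum of the eigenvalues to their number.

We first list the assumptions. Let $\sigma$ be the surface measure and $\nu$ the inner unit normal, and write
\[
\nd u=\delta^{1/2}\nabla(\delta^{-1/2}u)=\nabla u-\frac{\nabla\delta}{2\delta}\,u .
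\]
\begin{enumerate}
\item[(B)] $0\le b\in L^\infty(\Omega)$, and for $\sigma$-a.e.\ $y\in\partial\Omega$ there is a number $b(y)$ such that $r^{-d}\int_{\Omega\cap B_r(y)}|b-b(y)|\,dx\to0$ as $r\to0$.
\item[(H)] There are $c,C>0$ such that for all $u\in C_c^\infty(\Omega)$
\[
Q_b[u]:=\int_\Omega\Bigl(|\nabla u|^2+\frac{b^2-1/4}{\delta^2}|u|^2\Bigr)dx\ge c\|\nd u\|^2-C\|u\|^2 .
\]
\item[(V)] $V\in L^1(\Omega)$, and $V_-\in L^p(\Omega)$ for some $p>d/2$.
\end{enumerate}
The operator $H$ is defined by the form $Q_b[u]+\int V|u|^2$ on those $u$ in the domain of the closure of $Q_b$ for which $V_+|u|^2\in L^1$.

Let $c_\Omega>0$ be the weak Hardy constant, that is, the supremum of all $c$ for which $-\Delta-c\delta^{-2}$ is bounded below on $C_c^\infty(\Omega)$. Lemma~\ref{lem:hardy} shows that (H) holds in each of the following cases.
\begin{enumerate}
\item[(H1)] The infimum of $b^2$ over some neighborhood of $\partial\Omega$ exceeds $\frac14-c_\Omega$.
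\item[(H2)] $\Omega$ satisfies a uniform exterior ball condition (for instance, $\Omega$ is convex or $C^{1,1}$), and $b\ge0$ is arbitrary.
\end{enumerate}
For constant $b$ with $b^2<\frac14-c_\Omega$ the form is unbounded below, so (H1) misses only the threshold. Case (H2) includes the critical value $b=0$.

The billiard flow $\Phi_T$ on $\Omega\times\mathbb S^{d-1}$ is defined almost everywhere and preserves Lebesgue measure; see Appendix~\ref{app}. We call $\Omega$ \emph{non-periodic} if the periodic points of this flow form a null set. Let $N(\lambda)=\Tr(H-\lambda)_-^0$ be the number of eigenvalues of $H$ below $\lambda$, and let $L_{\gamma,d}=(2\pi)^{-d}\int_{\R^d}(1-|\xi|^2)_+^\gamma\,d\xi$.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^d$, $d\geq2$, be open and bounded with Lipschitz boundary, and assume {\rm(B), (H)} and {\rm(V)}. Then the following hold as $\lambda\to\infty$.
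\begin{enumerate}
\item[\rm(a)] $N(\lambda)=L_{0,d}|\Omega|\lambda^{d/2}+O(\lambda^{(d-1)/2})$.
\item[\rm(b)] For every $\gamma>0$,
\begin{equation}\label{eq:main}
\Tr(H-\lambda)_-^\gamma=L_{\gamma,d}|\Omega|\lambda^{\gamma+\frac d2}-\frac{L_{\gamma,d-1}}2\lambda^{\gamma+\frac{d-1}2}\int_{\partial\Omega}b\,d\sigma+o\bigl(\lambda^{\gamma+\frac{d-1}2}\bigr).
\end{equation}
\item[\rm(c)] If $\Omega$ is non-periodic, then \eqref{eq:main} also holds for $\gamma=0$.
\end{enumerate}
\end{thm}

For $d\ge2$, \cite[Theorem 1.1]{FL} is contained in the case $\gamma=1$. Indeed, the operator there is $h^2H-1$, the assumptions made there imply (B) and (V), and (H1) holds because $c_\Omega=\frac14$ for $C^1$ boundaries \cite{Da}.

\begin{cor}
If, in addition, $\partial\Omega$ lies in finitely many hyperplanes, then \eqref{eq:main} holds for all $\gamma\ge0$.
\end{cor}

\begin{proof}
Unfolding a periodic trajectory through $(x,\xi)$ gives an isometry $x\mapsto Ox+v$, from a fixed countable family, with $O\xi=\xi$ and $Ox+v=x+T\xi$ for some $T>0$. If $O\ne I$, then $\xi$ lies in a proper subspace. If $O=I$, then $\xi=v/|v|$. Hence $\Omega$ is non-periodic.
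\end{proof}

We have not been able to remove the non-periodicity assumption from (c). For smooth $\Omega$ and the Dirichlet Laplacian this would be Weyl's conjecture, which remains open; see \cite{Kr}.

Most earlier work concerns the Dirichlet Laplacian, that is, $b=\frac12$ and $V=0$. In that case (a) and (c) are due to Seeley \cite{Se} and Ivrii \cite{Iv} for smooth boundaries. Piecewise smooth boundaries are treated in \cite{Va}, and $C^1$ boundaries with a Dini-type condition in \cite{BI}. For Lipschitz sets the best general remainder known to us is Courant's $O(\lambda^{(d-1)/2}\log\lambda)$; see \cite{NS}. Part (b) for the Laplacian was proved by Frank and Larson, first for $\gamma\ge1$ \cite{FL2} and then for $\gamma>0$ \cite{FL3}, following Brown's result on the heat trace \cite{Br}. For planar Jordan domains, Baur \cite{Ba} expresses the Weyl remainder as a sum of eigenphases, building on work of Tang and Wang on P\'olya's inequality. As for singular terms, Kersten \cite{Ke} extends the weighted asymptotics of \cite[Corollary 1.2]{FL} to Lipschitz sets, and \cite{HWZ} treats milder singular potentials on smooth manifolds with boundary.

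Integrating the pointwise Weyl law up to the boundary loses a logarithm, because all dyadic boundary layers contribute the same error. We instead regard $N(\lambda)$ as the argument of a determinant, which we deform by an absorbing potential. By Jensen's formula, a thin absorbing layer changes the argument by $O(\lambda^{(d-1)/2})$. We then widen the layer. A wider layer reflects less, and the dyadic errors now form a geometric series. For (c) we show in addition that the waves which are reflected do not return in phase space to where they started.

Several tools are borrowed. Determinants and Jensen's formula are standard in non-selfadjoint spectral asymptotics; see \cite{Sj}. Our resolvent estimate adapts the Morawetz-type multipliers of Perthame and Vega \cite{PV}. The reflection of semiclassical measures goes back to G\'erard and Leichtnam \cite{GL}. Comparison with a half-space at almost every boundary point is used in \cite{Br,FL2}, and the idea of deducing (b) from an order-sharp bound and smoothed asymptotics comes from \cite{FL3}. The value of the second coefficient is taken from \cite{FL}.

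Section~\ref{sec:prel} introduces the absorbing operators and proves the resolvent estimate. Section~\ref{sec:local} contains local asymptotics in the bulk and near the boundary. Section~\ref{sec:prop}, which is needed only for (c), deals with propagation along the billiard flow. The theorem is proved in Section~\ref{sec:global}.

We write $\lesssim$ for inequalities up to a constant that may depend on $\Omega,b,V$. The trace and Hilbert--Schmidt norms of operators are $\|\cdot\|_1$ and $\|\cdot\|_2$, and $\mathfrak S_q$ is the Schatten class.

\section{Preliminaries}\label{sec:prel}

\subsection{Weighted Hardy inequalities}

\begin{lem}\label{lem:hardy}
Let $u\in C_c^\infty(\Omega)$.
\begin{enumerate}
\item[\rm(i)] For $0<\alpha\le2$ we have $\int\delta^\alpha(|\nabla u|^2+\delta^{-2}|u|^2)\le C_\alpha(\|\nd u\|^2+\|u\|^2)$.
\item[\rm(ii)] For $\varepsilon>0$ we have $\int V_-|u|^2\le\varepsilon\|\nd u\|^2+C_\varepsilon\|u\|^2$.
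\item[\rm(iii)] Each of {\rm(H1)} and {\rm(H2)} implies {\rm(H)}.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v=\delta^{-1/2}u$. Where $\Omega$ lies above a Lipschitz graph, $\delta$ is comparable to the vertical distance $r$ from the graph. So (i) follows from $\int_0^\infty r^{\alpha-1}|v|^2\le4\alpha^{-2}\int_0^\infty r^{\alpha+1}|v'|^2$, a partition of unity and $|\nabla u|\le|\nd u|+|u|/(2\delta)$.

The H\"older and Sobolev inequalities on Whitney cubes give
\[
\int V_-|u|^2\lesssim\|V_-\|_{L^p}\int\delta^{2-d/p}(|\nabla u|^2+\delta^{-2}|u|^2).
\]
We may assume $p<\infty$. Splitting $V_-$ into a bounded part and a part that is small in $L^p$, we get (ii).

Under (H1) we have $Q_b[u]\ge c\|\nabla u\|^2-C\|u\|^2$, and Hardy's inequality gives (H). Under (H2), with exterior balls of radius $r_0$, the function $\delta+r_0$ is the infimum of the distances to their centres. Hence $\Delta\delta\le(d-1)/r_0$ as a distribution, and
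\[
Q_b[u]\ge\|\nd u\|^2+\frac12\int\nabla\delta\cdot\nabla|v|^2\ge\|\nd u\|^2-\frac{d-1}{2r_0}\int\delta^{-1}|u|^2 .
\]
Now use $\delta^{-1}\le\varepsilon\delta^{-3/2}+C_\varepsilon$ and (i) with $\alpha=\frac12$.
\end{proof}

\subsection{Rescaling and absorption}

From now on $h>0$ is small, $\Omega_h=h^{-1}\Omega$, and $\delta$ denotes the distance to $\partial\Omega_h$. Functions and operators on $\Omega_h$ are extended by zero. We put
\[
n=h^{1-d},\qquad\Lambda=(1+\delta)^{-2}.
\]
Since $|\{\delta<r\}|\lesssim nr$ for all $r>0$, every non-increasing $\phi\ge0$ satisfies
\begin{equation}\label{eq:layer}
\int_{\Omega_h}\phi(\delta)\,dx\lesssim n\int_0^\infty\phi(r)\,dr .
\end{equation}

The argument for Lemma~\ref{lem:hardy}(i) gives, uniformly in $h$ and $y$,
\begin{equation}\label{eq:tight}
\int_{B_1(y)}\delta^{-1}|u|^2\lesssim\int_{B_C(y)}(|\nd u|^2+|u|^2).
\end{equation}
Moreover, the map $u\mapsto\one_{B_1(y)}u$, from the norm $\|\nd u\|+\|u\|$ to $L^2$, has singular values $O(j^{-1/d})$, again uniformly. To see this, flatten the boundary and cover the ball by $O(\varepsilon^{-d})$ cubes of side $\varepsilon$. On each cube, $v=\delta^{-1/2}u$ satisfies the Poincar\'e inequality $\int x_d|v-\bar v|^2\lesssim\varepsilon^2\int x_d|\nabla v|^2$, where $\bar v$ is the weighted mean. Summing over balls, we find that for fixed $c>0$
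\begin{equation}\label{eq:schatten}
u\mapsto e^{-c|x-y|}u\quad\text{is bounded in }\mathfrak S_{d+1}\text{ between the same spaces, uniformly in }h,y .
\end{equation}
In particular, all our operators have compact resolvent.

Until Section~\ref{sec:V} we keep only the part of $V$ next to the boundary. Let $H_h=-\Delta+W$ in $L^2(\Omega_h)$, where
\[
W=\frac{b(hx)^2-1/4}{\delta^2}+V_h+c_h,\qquad V_h=h^2V(hx)\one_{\{\delta<1\}} .
\]
The constant $c_h\in[0,h^2]$ is chosen so that $P=H_h-1$ is invertible. By (H) and Lemma~\ref{lem:hardy}(ii), the form $Q$ of $H_h$ satisfies
\begin{equation}\label{eq:coerc}
Q[u]\ge c\int(|\nd u|^2+|V_h||u|^2)-Ch^2\|u\|^2,\qquad\text{and}\quad|W|\lesssim\Lambda\ \text{ on }\{\delta\ge1\}.
\end{equation}

For $|a|\le\frac12$, $t\in[0,\infty]$ and $\tau\ge0$ we consider
\[
A=P-a\Lambda-i\Gamma,\qquad\Gamma=\Gamma_t+\tau,\qquad
\Gamma_t=\begin{cases}Mt\Lambda,&t\le1,\\[1mm] \dfrac M{(1+\delta)(1+\delta/t)},&t\ge1.\end{cases}
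\]
The constant $M\ge1$ is fixed below. The parameter $a$ is zero except in the proof of Lemma~\ref{lem:jensen}, which uses the estimates of Sections~\ref{sec:prel} and~\ref{sec:bulk}. With $t_*=\min\{t,1\}$,
\begin{equation}\label{eq:Gamma}
t_*\Lambda\le\Gamma_t\le M,\qquad|\nabla\Gamma_t|\le\frac{2\Gamma_t}{1+\delta}\le2M\Lambda,\qquad0\le\partial_t\Gamma_t\lesssim(1+t+\delta)^{-2}.
\end{equation}
The operator $A$ equals its transpose, and it is invertible if $t>0$.

Let $Au=f$ and put $e=e(u)=|u|^2+|\nd u|^2+|V_h||u|^2$. For real Lipschitz $\phi$, test the equation with $\phi u$ and take imaginary parts. Then test it with $\phi^2u$, take real parts, and use \eqref{eq:coerc} and $\Re Q(\phi^2u,u)=Q[\phi u]-\int|\nabla\phi|^2|u|^2$. This gives
\begin{align}
\int\phi\Gamma|u|^2&=\Im\int\bar u\,\nabla\phi\cdot\nd u-\Im\int\phi\bar uf,\label{eq:im}\\
\int\phi^2e&\lesssim\int(\phi^2+|\nabla\phi|^2)|u|^2+\int\phi^2|f|^2.\label{eq:cacc}
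\end{align}
The constant in \eqref{eq:cacc} does not depend on $\Gamma$. Thus there is $C_0\ge1$, independent of $M$, such that
\begin{equation}\label{eq:cacc2}
\int\phi\,e\le C_0\int\phi(|u|^2+|f|^2)\qquad\text{whenever }\phi>0,\ |\nabla\phi|\le2\phi .
\end{equation}
We fix $M=2C_0$.

\subsection{Local trace estimates}

For $y\in\overline{\Omega_h}$ put $\jx=1+|x-y|$ and $\rho=e^{\kappa|x-y|}$, where $\kappa>0$ is a small constant. Let $A_y=-\Delta-1-i\Gamma(y)$ in $L^2(\R^d)$. By \eqref{eq:coerc} and \eqref{eq:Gamma}, if $\delta(y)\ge2$, the difference of the potentials satisfies
\begin{equation}\label{eq:frozen}
|A-A_y|\lesssim\jx\Lambda(y)\qquad\text{on }B_{\delta(y)/2}(y).
\end{equation}
By a \emph{regular resolvent} we mean $(A+2)^{-1}$ or, if $\tau\ge1$, also $A^{-1}$. Fix $m=2d+7$.

\begin{lem}\label{lem:regular}
Let $S$ be a product of $k$ regular resolvents, $m\le k\le2m+1$, and let $S^0$ be the same product for $A_y$. Then
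\[
\|\rho S\rho^{-2}\|_1\lesssim(1+\tau)^{-2},\qquad\|\rho(S-S^0)\rho^{-2}\|_1\lesssim(1+\tau)^{-2}\Lambda(y).
\]
\end{lem}

\begin{proof}
Let $S_j$ be one of the factors, $u=S_jf$ and $1\le\alpha\le2$. Test the equation with $\rho^{2\alpha}u$. For small $\kappa$, the real and imaginary parts give
\[
(1+\tau)\|\rho^\alpha u\|+\|\rho^\alpha e^{1/2}\|\lesssim\|\rho^\alpha f\| .
\]
Hence, for fixed $\alpha<\alpha'$ in $[1,2]$, the operator $\rho^\alpha S_j\rho^{-\alpha'}$ has norm $O((1+\tau)^{-1})$ and is bounded in $\mathfrak S_{d+1}$ by \eqref{eq:schatten}. The same is true of $S_j^0$. Divide $[1,2]$ into $k$ equal intervals and factor $\rho S\rho^{-2}$ accordingly. H\"older's inequality gives the first bound, for both $S$ and $S^0$.

For the second bound we may assume $\delta(y)\ge4$. Let $\theta$ be a smooth cutoff, supported in $B_{\delta(y)/2}(y)$ and equal to $1$ on $B_{\delta(y)/4}(y)$. Then
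\[
S_j-S_j^0=S_j\bigl([\Delta,\theta]-\theta(A-A_y)\bigr)S_j^0+S_j(1-\theta)-(1-\theta)S_j^0 .
\]
By \eqref{eq:frozen} and the spare factor $\rho^{\alpha-\alpha'}$, we get $\|\rho^\alpha(S_j-S_j^0)\rho^{-\alpha'}\|\lesssim\Lambda(y)$. Now write $S-S^0$ as a telescoping sum and estimate the remaining factors as before.
\end{proof}

\subsection{A resolvent estimate}

The next proposition gives a uniform bound of Agmon--H\"ormander type. It also shows that solutions are almost outgoing when the absorbing layer is wide.

\begin{prop}\label{prop:res}
Let $t>0$, $\tau\le1$, $y\in\overline{\Omega_h}$ and $u=A^{-1}f$. Put $r=|x-y|$ and $Z=\nabla u-iu\nabla r$. Then
\begin{equation}\label{eq:AH}
\sup_{R\ge1}\frac1R\int_{B_R(y)}e\lesssim t_*^{-2}\|\jx f\|^2,\qquad\int\Gamma e\lesssim t_*^{-1}\|\jx f\|^2 .
\end{equation}
If $\delta(y)\ge6$ and $1\le R\le\min\{t,\delta(y)/2\}$, then
\begin{equation}\label{eq:somm}
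\int_{B_R(y)}|Z|^2\lesssim\|\jx^2f\|^2 .
\end{equation}
For $u=A_y^{-1}f$ and $e=|u|^2+|\nabla u|^2$ these bounds hold with $t_*$ replaced by $1$ and for all $R\geq1$. In that case also $\tau\int\exp(c\tau r)\,e\,dx\lesssim\|\rho f\|^2$ for some $c>0$.
\end{prop}

\begin{proof}
Put $J=\Im(\bar u\partial_ru)$ and $\mathcal L=|\nabla u|^2-|u|^2$, so that
\begin{equation}\label{eq:square}
|\nabla u|^2-J=\tfrac12(|Z|^2+\mathcal L),\qquad|u|^2-J=\tfrac12(|Z|^2-\mathcal L).
\end{equation}
For $R\ge1$ let $p=r(R^2+r^2)^{-1/2}$. Then $0<p'\le p/r\le1/R$, and $p'\gtrsim1/R$ for $r\le R$. Let $\chi=\chi(\delta)$ be a Lipschitz cutoff which is $0$ for $\delta\le2$ and $1$ for $\delta\ge3$. On its support $u$ is in $H^2$, $e$ is comparable to $|u|^2+|\nabla u|^2$, and
\[
\Delta u+(1+i\Gamma)u=O(|f|+\Lambda|u|).
\]
Put $\phi=\frac12\bigl((d-1)p/r+\Gamma p\bigr)$. We multiply this equation by $\chi p\,\partial_r\bar u$, by $\chi p\bar u$ and by $\chi\phi\bar u$, and take the real, imaginary and real part, respectively. Since $|\nabla\chi|+|\nabla\Gamma|\lesssim\Lambda$, integration by parts gives
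\begin{align}
\int\chi\Bigl[p'|\partial_ru|^2+\frac pr\bigl(|\nabla u|^2-|\partial_ru|^2\bigr)-\frac12\Bigl(p'+(d-1)\frac pr\Bigr)\mathcal L-\Gamma pJ\Bigr]&=O(\mathcal E),\label{eq:m1}\\
\int\chi\bigl[\Gamma p|u|^2-p'J\bigr]&=O(\mathcal E),\label{eq:m2}\\
\int\chi\phi\mathcal L&=O(\mathcal E),\label{eq:m3}
\end{align}
where
\[
\mathcal E=\int\Bigl(\Lambda+\frac\Gamma R+\frac1{R^2+r^2}\Bigr)e+\int\min\Bigl\{1,\frac\jx R\Bigr\}|f|e^{1/2}.
\]
Add \eqref{eq:m1} and \eqref{eq:m2}, and use $p/r\ge p'$ and \eqref{eq:square}. The terms containing $\mathcal L$ add up to $-\int\chi\phi\mathcal L$. So \eqref{eq:m3} yields
\begin{equation}\label{eq:m4}
\int\chi p'|Z|^2\lesssim\mathcal E .
\end{equation}

Let $\mathcal M=\sup_{R\ge R_0}R^{-1}\int_{B_R(y)}e$, which is finite. Since $|\nabla u|^2+|u|^2=|Z|^2+2J$ and $1-\chi\lesssim\Lambda\le\Gamma/t_*$, the bounds \eqref{eq:m2} and \eqref{eq:m4} imply
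\[
\mathcal M\lesssim t_*^{-1}\int\Gamma e+R_0^{-1}\mathcal M+\|\jx f\|(R_0\mathcal M)^{1/2}.
\]
Here we used the dyadic estimates $\int(R^2+r^2)^{-1}e\lesssim\mathcal M/R$ for $R\ge R_0$, and $\int\jx^{-2}e\lesssim R_0\mathcal M$. Fix $R_0$ so large that the middle term is absorbed. By \eqref{eq:im} with $\phi=1$ and \eqref{eq:cacc2} with $\phi=\Gamma$,
\[
\int\Gamma e\lesssim\|\jx f\|\mathcal M^{1/2}+\|f\|^2 .
\]
The last two inequalities prove \eqref{eq:AH}.

Now let $t\ge1$. The function $\psi=(1+\delta)^{-1}$ satisfies $|\nabla\psi|=\Lambda$ and $M\Lambda\le\Gamma(\psi+t^{-1})$. By \eqref{eq:im} with $\phi=\psi$ and \eqref{eq:cacc2} with $\phi=\Lambda$,
\[
M\int\Lambda|u|^2\le C_0\int\Lambda(|u|^2+|f|^2)+\int\psi|f||u|+t^{-1}\int\Gamma|u|^2 .
\]
Recall that $M=2C_0$, and note that $\psi(x)\le\jx\psi(y)$. With \eqref{eq:AH} and \eqref{eq:cacc2} we obtain
\[
\int\Lambda e\lesssim\bigl(t^{-1}+\psi(y)\bigr)\|\jx^2f\|^2 .
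\]
For $R$ as in \eqref{eq:somm} it follows that $\mathcal E\lesssim R^{-1}\|\jx^2f\|^2$, and \eqref{eq:m4} gives \eqref{eq:somm}.

For $A_y$ the same proof works with $\chi=1$ and without the terms containing $\Lambda$. The last assertion follows from \eqref{eq:im} and \eqref{eq:cacc2}, applied to bounded truncations of $\exp(c\tau r)$, together with \eqref{eq:AH}.
\end{proof}

\section{Local asymptotics}\label{sec:local}

\subsection{Local asymptotics in the bulk}\label{sec:bulk}

Define
\[
\Psi(z)=\Bigl(\frac2{z+2}\Bigr)^m,\qquad g(z)=\frac{\Psi(z)^2}z,\qquad g_0(s)=\int_{\R^d}g(|\xi|^2-1-is)\,\frac{d\xi}{(2\pi)^d}\quad(s>0).
\]
Moving the contour of the radial integral away from the pole shows that $|g_0(s)|+|g_0'(s)|\lesssim(1+s)^{-2}$. For $t>0$ the operator $g(A)$ is trace class, so its kernel has an integrable diagonal. We compare this diagonal with its semiclassical value by setting
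\[
\dd(x)=g(A)(x,x)-g_0(\Gamma(x)).
\]

\begin{prop}\label{prop:bulk}
For $t>0$ and $y\in\Omega_h$, the quantity $I(y)=\int_{\Omega_h\cap B_1(y)}|\dd|$ satisfies
\begin{align}
I(y)&\lesssim t_*^{-1}&&\text{if }\tau\le1,\label{eq:b1}\\
I(y)&\lesssim t^{-1/4}+(1+\delta(y))^{-1/4}&&\text{if }\tau\le1\le t,\label{eq:b2}\\
I(y)&\lesssim t_*^{-1}\tau^{-2}\Lambda(y)&&\text{if }\tau>0.\label{eq:b3}
\end{align}
\end{prop}

\begin{proof}
Let $B=B_1(y)$. We must estimate $\int\phi\,\dd$ for $|\phi|\le\one_{B\cap\Omega_h}$. We have $\Tr\phi g(A_y)=g_0(\Gamma(y))\int\phi$, and $|g_0(\Gamma(x))-g_0(\Gamma(y))|\lesssim(1+\tau)^{-2}\Lambda(y)$ on $B$. For $\tau\ge1$, \eqref{eq:b3} therefore follows from Lemma~\ref{lem:regular}. For $\tau\le1$ write
\begin{equation}\label{eq:factor}
\Tr\phi g(A)=\Tr\bigl[(\phi\Psi(A)\rho)\,(\rho^{-1}A^{-1}\rho^{-1})\,(\rho\Psi(A)\one_B)\bigr].
\end{equation}
By Lemma~\ref{lem:regular} and transposition, the outer factors are bounded in trace norm and differ by $O(\Lambda(y))$ from those for $A_y$. The middle factor has norm $O(t_*^{-1})$ by \eqref{eq:AH}. This proves \eqref{eq:b1}, and we may now assume that $\delta(y)\ge6$.

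It remains to compare the middle factors. Let $\|\rho f\|,\|\rho f'\|\le1$, $u=A^{-1}f$ and $u'=A_y^{-1}f'$. Let $1\le R\le\delta(y)/2$, and let $\theta$ be a radial cutoff, supported in $B_R(y)$ and equal to $1$ on $B_{R/2}(y)$. Green's formula and the symmetry of $A_y$ give
\begin{equation}\label{eq:green}
\int f'(A^{-1}-A_y^{-1})f=\int\nabla\theta\cdot(u\nabla u'-u'\nabla u)+\int\theta(A_y-A)uu'+O\bigl(t_*^{-1}\exp(-cR)\bigr).
\end{equation}
If $Z'$ is formed from $u'$ as $Z$ is from $u$, then $u\nabla u'-u'\nabla u=uZ'-u'Z$. For $1\le R\le t$, Proposition~\ref{prop:res} and \eqref{eq:frozen} thus bound the right side of \eqref{eq:green} by $C(R^{-1/2}+R^2\Lambda(y))$. The choice $R=\min\{t,\delta(y)\}^{1/2}$ gives \eqref{eq:b2}.

For \eqref{eq:b3} take $R=\delta(y)/2$ and use the exponential decay of $u'$. The first term in \eqref{eq:green} is then $O\bigl(t_*^{-1}(\tau R)^{-1/2}\exp(-c\tau R)\bigr)$. The second is bounded by a constant times
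\[
t_*^{-1}\Lambda(y)\sum_{j\ge0}2^{3j/2}\tau^{-1/2}\exp(-c\tau2^j)\lesssim t_*^{-1}\tau^{-2}\Lambda(y).\qedhere
\]
\end{proof}

\subsection{Local asymptotics near the boundary}

Call $y\in\partial\Omega$ \emph{good} if three conditions hold: the local graph function is differentiable at $y$ and its gradient has a Lebesgue point there; the limit in (B) holds at $y$; and $r^{1-d}\int_{\Omega\cap B_r(y)}|V|\to0$. Almost every $y$ is good; for the last condition see \cite[Section 2.4.3]{EG}.

At a good point we use coordinates with origin $y/h$ and with $\nu(y)$ as the $x_d$-direction, and we put $\beta=b(y)$ and $\rho=e^{\kappa|x|}$. As $h\to0$, the set $\Omega_h$ converges locally to $\R^d_+$. On compact subsets of $\R_+^d$ we have $\delta\to x_d$ uniformly, $V_h\to0$ in $L^1$, and $W-V_h\to(\beta^2-\frac14)x_d^{-2}$ boundedly and in measure. Also $\nabla\delta\to\nabla x_d$ in $L^2_{\rm loc}$, because it converges weakly and has length one. Let
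\[
\mathbb A=-\Delta+(\beta^2-\tfrac14)x_d^{-2}-1-i\Gamma(x_d)\qquad\text{in }L^2(\R^d_+),
\]
with the Friedrichs boundary condition.

We shall use the following compactness property. Suppose that $Au_h=f_h$, that $f_h\rightharpoonup f$ in $L^2_{\rm loc}$, and that $e(u_h)$ is bounded in $L^1_{\rm loc}(\R^d)$. By Rellich's theorem and \eqref{eq:tight}, a subsequence of $u_h$ converges in $L^2_{\rm loc}(\R^d)$. By the Schwarz inequality, $V_hu_h\to0$ in $L^1_{\rm loc}(\R^d_+)$. So the limit $u$ solves the differential equation $\mathbb Au=f$, and it inherits the bounds on $u_h$ and $\nd u_h$, now with $\delta=x_d$.

After a Fourier transform in $x'$, the equation becomes an ordinary differential equation for $\hat u(\xi',\cdot)$. Its homogeneous solutions behave at $0$ like $x_d^{1/2+\beta}$ and $x_d^{1/2-\beta}$, the latter being replaced by $x_d^{1/2}\log x_d$ if $\beta=0$. The condition $\nd u\in L^2$ excludes the second behavior, and hence selects the Friedrichs condition. We call such solutions \emph{regular}.

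\begin{lem}\label{lem:blow}
Let $y$ be good, let $t$ be fixed and let $h\to0$.
\begin{enumerate}
\item[\rm(i)] If $\tau=\tau_h$ converges and $S$ is as in Lemma~\ref{lem:regular}, then $\rho S\rho^{-2}$ converges in trace norm to the corresponding operator for $\mathbb A$.
\item[\rm(ii)] If $t>0$ and $\tau\in(0,1]$ is fixed, then $\rho^{-1}A^{-1}\rho^{-1}\to\rho^{-1}\mathbb A^{-1}\rho^{-1}$ weakly.
\item[\rm(iii)] If $0<t<\infty$, $\tau_h\to0$ and $\tau_h/h\to\infty$, then $\rho^{-1}A^{-1}\rho^{-1}$ converges weakly to an operator $G_t$ which depends only on $\beta$ and $t$. Moreover, $tG_t\to0$ weakly as $t\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) and (ii) the limits of solutions are regular and lie in $L^2$, so they are given by the resolvents of $\mathbb A$. With \eqref{eq:AH} this proves (ii). In (i) it shows that each factor $\rho^\alpha S_j\rho^{-\alpha'}$ maps weakly convergent sequences to strongly convergent ones, with the expected limit. The factors therefore converge in norm. Being bounded in $\mathfrak S_{d+1}$, they converge in $\mathfrak S_{d+2}$, and (i) follows.

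In (iii), let $f\in C_c^\infty(\R^d_+)$ and let $u$ be a limit point of $u_h=A^{-1}f$. By \eqref{eq:AH}, $\int\Lambda e(u)<\infty$. The potential in $\mathbb A$ is integrable at $x_d=\infty$. So for a.e.\ $|\xi'|>1$ the function $\hat u(\xi',\cdot)$ decays exponentially, while for a.e.\ $|\xi'|<1$
\[
\hat u(\xi',x_d)=\alpha_+(\xi')e^{ikx_d}+\alpha_-(\xi')e^{-ikx_d}+o(1),\qquad k=\sqrt{1-|\xi'|^2}.
\]
A regular solution of the homogeneous equation satisfies $\int\Gamma_t|\hat u|^2dx_d=k(|\alpha_-|^2-|\alpha_+|^2)$, with zero on the right in the decaying case. Hence $u$ is uniquely determined once we show that $\alpha_-=0$.

Let $\phi\in C_c^\infty(\{|\xi'|<1\})$ and, for $x_d>0$,
\[
v_h(x)=\int\phi(\xi')\exp\Bigl(-i\xi'\cdot x'+ix_d\sqrt{1+i\tau_h-|\xi'|^2}\Bigr)d\xi' .
\]
Then $(\Delta+1+i\tau_h)v_h=0$ and $\int(|v_h|^2+|\nabla v_h|^2)dx'\lesssim\exp(-c\tau_hx_d)$. By non-stationary phase there is $\varepsilon>0$ such that $v_h$ and $\nabla v_h$ decay rapidly outside the cone $x_d\ge2\varepsilon|x|$, uniformly in $h$.

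Let $\chi$ be the product of two smooth cutoffs. The first is homogeneous of degree zero, equals $1$ on that cone and vanishes for $x_d\le\varepsilon|x|$. The second equals $1$ for $|x|\le\varepsilon_0/h$ and vanishes for $|x|\ge2\varepsilon_0/h$. Since $\partial\Omega$ is differentiable at $y$, we can choose $\varepsilon_0>0$ so that $\delta\ge\varepsilon|x|/2$ on $\supp\chi$. Let $\theta_R=\theta(x_d/R)$, where $\theta$ is smooth, $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

For large $R$, multiply $Au_h=f$ by $\theta_R\chi v_h$ and integrate by parts. On the support we have $|W|+\Gamma_t\le C_t|x|^{-2}$, so by \eqref{eq:AH} the potential contributes $O(1/R)$. So do the derivatives of the conical cutoff. The derivatives of the second cutoff contribute $O(\exp(-c\tau_h/h))=o(1)$. With $v$ the function $v_h$ for $\tau_h=0$, we obtain in the limit
\[
\int u\,(\theta_R''v+2\theta_R'\partial_dv)\,dx=O(1/R).
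\]
By Plancherel's theorem, the left side tends to $2i\int\phi k\alpha_-\,d\xi'$ as $R\to\infty$. Dominated convergence applies here, because the differential equation bounds $\sup_{x_d\ge1}|\hat u|$ on $\supp\phi$ by a square integrable function of $\xi'$. Thus $\alpha_-=0$.

Finally, let $u_t$ be the solution just obtained. By \eqref{eq:AH}, $tu_t$ is bounded in $L^2(\Lambda\,dx)$ as $t\to0$. For $|\xi'|\ne1$, the regular solution and the outgoing (or decaying) solution of the homogeneous equation depend continuously on $t\geq0$. At $t=0$ they are $x_d^{1/2}J_\beta(kx_d)$ and $x_d^{1/2}H^{(1)}_\beta(kx_d)$, with $k$ positive or positive imaginary, and their Wronskian is not zero. So $\hat u_t$ converges almost everywhere as $t\to0$, and $tu_t\to0$ weakly.
\end{proof}

To add up these local limits, fix a radial $\omega_0\in C_c^\infty(B_1(0))$ with $\omega_0\geq0$ and $\omega_0=1$ on $B_{1/2}(0)$. For $L\ge1$, $R\ge4L$, $y\in\partial\Omega$ and $\delta(x)\le L$ put
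\[
\omega_{h,y}(x)=\omega_0\Bigl(\frac{x-y/h}R\Bigr)\Big/\int_{\partial\Omega_h}\omega_0\Bigl(\frac{x-z}R\Bigr)d\sigma(z).
\]
The denominator is $\gtrsim R^{d-1}$ for small $h$. By Fubini's theorem,
\begin{equation}\label{eq:avg}
\frac1n\int_{\{\delta\le L\}}f\,dx=\int_{\partial\Omega}\int_{\{\delta\le L\}}\omega_{h,y}f\,dx\,d\sigma(y).
\end{equation}
At a good point, $\omega_{h,y}$ converges uniformly to a smooth function $\omega$. For $0\le x_d\le L$ it satisfies $\omega\lesssim R^{1-d}$, $|\nabla\omega|\lesssim R^{-d}$ and $\int\omega(x',x_d)\,dx'=1$.

\begin{prop}\label{prop:bdry}
The following hold as $h\to0$.
\begin{enumerate}
\item[\rm(i)] For $t=\infty$ and fixed $\tau>0$, $n^{-1}\int\dd$ converges.
\item[\rm(ii)] For $0<t<\infty$, $t\neq1$, and $\tau_h$ as in Lemma~\ref{lem:blow}{\rm(iii)}, $n^{-1}\int(\partial_t\Gamma_t)\dd$ converges to a limit $D(t)$ which does not depend on $(\tau_h)$. Moreover, $tD(t)\to0$ as $t\to0$.
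\item[\rm(iii)] With $C_k=(2\pi)^{-k}\int_{\R^k}(1+|\xi|^2)^{-2m}d\xi$,
\[
\Tr(H_h+1)^{-2m}=C_d|\Omega_h|-\frac n2C_{d-1}\int_{\partial\Omega}b\,d\sigma+o(n).
\]
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:layer}, the region $\delta>L$ contributes $O(\tau^{-2}/L)$ in (i) and $O(t_*^{-1}/L)$ in (ii); here we use \eqref{eq:b3} and \eqref{eq:b1}, respectively. For the region $\delta\le L$ we use \eqref{eq:avg}. The inner integral there is bounded. At good points it converges, by Lemma~\ref{lem:blow} and \eqref{eq:factor} with a larger ball $B$. Dominated convergence, followed by $L\to\infty$, gives the limits.

For $\mathbb A$, the outer factors in \eqref{eq:factor} are continuous at $t=0$ in trace norm, by the resolvent identity. The middle factor $G_t$ satisfies $\|tG_t\|\lesssim1$ and $tG_t\to0$ weakly. Hence $\limsup_{t\to0}|tD(t)|\lesssim1/L$ for every $L$, which completes (ii).

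For (iii) argue in the same way with $t=\tau=0$, using Lemma~\ref{lem:regular} for $\delta>L$. We find that $n^{-1}(\Tr(H_h+1)^{-2m}-C_d|\Omega_h|)$ converges to
\begin{equation}\label{eq:half}
\int_{\partial\Omega}\int_0^\infty\bigl[(\mathbb A+2)^{-2m}(x,x)-C_d\bigr]dx_d\,d\sigma(y).
\end{equation}
The Fourier and Hankel transforms diagonalize $\mathbb A$ and give, for $\lambda>0$,
\[
(\mathbb A+1-\lambda)_-(x,x)=\lambda^{1+d/2}\bigl(L_{1,d}-L_{1,d-1}\Pi_\beta(\sqrt\lambda\,x_d)\bigr),
\]
where $\Pi_\beta(r)=\int_0^1(1-\xi^2)^{(d+1)/2}\bigl(\pi^{-1}-\xi rJ_\beta(\xi r)^2\bigr)d\xi$. By \cite[Lemmas A.1 and A.2]{FL}, for every $\beta\ge0$ we have $\Pi_\beta(r)=O(r^{-2})$ as $r\to\infty$ and $\int_0^\infty\Pi_\beta=\beta/2$. Integrating in $\lambda$ against the second derivative of $(1+\lambda)^{-2m}$, we see that the inner integral in \eqref{eq:half} equals $-\beta C_{d-1}/2$.
\end{proof}

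\section{Propagation along the billiard flow}\label{sec:prop}

In this section $0<t<\infty$ and $\eta>0$ are fixed, $\tau=\eta h$, and
\[
X=h^{1/2}A^{-1}\Psi(A).
\]
Constants may depend on $t$ and $\eta$, except where $\eta$ is displayed. By Lemma~\ref{lem:regular}, \eqref{eq:AH} and transposition, for $R\geq1$,
\begin{equation}\label{eq:X}
\|X\one_{B_1(y)}\|_2^2+\|\one_{B_1(y)}X\|_2^2\lesssim\eta^{-1},\qquad\|\one_{B_R(y)}X\one_{B_1(y)}\|_2^2\lesssim hR .
\end{equation}
Also $\|X\|\lesssim h^{-1/2}$. In particular, $h^d|\Tr X^2|\le h^d\|X\|_2^2\lesssim\eta^{-1}$.

\begin{prop}\label{prop:prop}
If $\Omega$ is non-periodic, then $h^d\Tr X^2\to0$ as $h\to0$.
\end{prop}

\begin{proof}
For $\phi\in C_c^\infty(\Omega\times\R^d)$ let $\Op(\phi)$ be the Weyl quantization of $\phi(hx,\xi)$. We multiply it on both sides by a cutoff $\chi(hx)$, with $\chi\in C_c^\infty(\Omega)$ equal to $1$ near the projection of $\supp\phi$. For semiclassical measures we refer to \cite{GMMP}.

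\smallskip\noindent\textbf{Step 1: The semiclassical measure.}
The kernels $h^{-d/2}X(x/h,x'/h)$ are bounded in $L^2(\Omega\times\Omega)$. By \eqref{eq:X} they do not concentrate at the boundary, and by \eqref{eq:cacc} they are $h$-oscillating in the interior. Along a subsequence they have a semiclassical measure $\mathfrak M$ on $(\Omega\times\R^d)^2$, characterized by
\[
h^d\Tr\bigl(\Op(\phi)X\Op(\psi)X^*\bigr)\to\int\phi(z)\psi(w)\,d\mathfrak M(z,w).
\]
The measure of $X^*$ is the image of $\mathfrak M$ under $(z,w)\mapsto(w,z)$. It suffices to show that these two measures are mutually singular. Indeed, the joint measure of $X$ and $X^*$ is absolutely continuous with respect to both, and its total mass is $\lim h^d\Tr X^2$.

The second bound in \eqref{eq:X}, with $R=\varepsilon/h$, shows that $\mathfrak M(\{z=w\})=0$. Next let $\alpha\in C_c^\infty(\Omega)$. The equation for $X$ and \eqref{eq:cacc} give $\|(-\Delta-1-ih)\alpha(hx)X\|\lesssim h^{1/2}$. So, for continuous $\alpha_1$ and $q$ of compact support,
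\[
h^d\|\alpha_1(hx)q(-i\nabla)\alpha(hx)X\|_2^2\le C_\alpha\|\alpha_1\|_{L^2}^2\int\frac{h\,|q(\xi)|^2\,d\xi}{(|\xi|^2-1)^2+h^2}.
\]
Hence the $z$-marginal of $\mathfrak M$ lives on $\Omega\times\mathbb S^{d-1}$ and has a locally bounded density $\mu$ there. By \eqref{eq:X}, $\int\mu(x,\xi)\,d\xi\lesssim1$ for a.e.\ $x$.

\smallskip\noindent\textbf{Step 2: Transport in the interior.}
Fix $\psi\in C_c^\infty(\Omega\times\R^d)$ with $0\le\psi\le1$, and put $U=X\Op(\psi)$. The $z$-marginal of $\psi(w)^2\mathfrak M$ has a density $\mu_\psi\le\mu$, and $h^d\Tr(U^*\Op(\phi)U)\to\int\phi\mu_\psi$.

We have $AU=h^{1/2}\Psi(A)\Op(\psi)$. Lemma~\ref{lem:regular} gives
\[
\|(\Psi(A)-\Psi(-\Delta-1))\Op(\psi)\|_2\lesssim h^{1-d/2}.
\]
So if $\phi$ is real and its support is disjoint from $\supp\psi$, then $h^{d-1}\Tr(U^*\Op(\phi)AU)=O(h^{1/2})$. Take the imaginary part, and note that $W$ and $\Gamma_t$ are $O(h^2)$ on the support of $\Op(\phi)$. This yields
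\begin{equation}\label{eq:transport}
\xi\cdot\nabla_x\mu_\psi=-\eta\mu_\psi\qquad\text{outside }\supp\psi .
\end{equation}
By Lemma~\ref{lem:trace}, $\mu_\psi$ has boundary values $\mu_\psi(y,\xi)$.

\smallskip\noindent\textbf{Step 3: Reflection.}
We claim that for a.e.\ $(y,\xi)\in\partial\Omega\times\mathbb S^{d-1}$ with $\xi\cdot\nu(y)>0$,
\begin{equation}\label{eq:reflect}
\mu_\psi(y,\xi)\le\mu_\psi\bigl(y,\xi-2(\xi\cdot\nu)\nu\bigr).
\end{equation}

Let $u_j$ be the images under $U$ of an orthonormal basis. By \eqref{eq:X} and \eqref{eq:cacc}, $\sum_j\int_Be(u_j)\lesssim1$ for every unit ball $B$. Let $\alpha\geq0$ be smooth and supported so close to $\partial\Omega$ that its support does not meet that of the cutoff in $\Op(\psi)$. By Lemma~\ref{lem:regular}, $\sum_j|Au_j|^2$ has exponentially small integral over a macroscopic neighborhood of $\supp\alpha(h\,\cdot)$.

Fix a unit vector $\nu_0$ and $k\in C_c^\infty(\nu_0^\perp)$, supported in the unit ball. Let $k*u$ denote convolution along $\nu_0^\perp$, and put
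\[
q(\xi)=|\hat k(\xi)|^2,\qquad\mathbf J(u)=\Im\bigl(\overline{k*u}\,\nabla(k*u)\bigr).
\]
Let $\chi_L=\chi_1(\delta/L)$, where $L\ge3$ and $\chi_1$ is smooth, $0$ on $[0,1]$ and $1$ on $[2,\infty)$. On $\{\delta\ge L\}$,
\[
\operatorname{div}\mathbf J(u)=-\eta h|k*u|^2+\Im\Bigl(\overline{k*u}\;k*\bigl((W-i\Gamma_t)u-Au\bigr)\Bigr).
\]
Multiply by $h^{d-1}\alpha(hx)\chi_L$, integrate, and sum over $u=u_j$. By \eqref{eq:layer} the last term contributes $O(1/L)+o(1)$. Letting $h\to0$ and using \eqref{eq:kinetic}, we get
\begin{equation}\label{eq:flux}
\iint\alpha q\mu_\psi\,\xi\cdot\nu\,d\xi\,d\sigma\le\limsup_{h\to0}\frac1n\sum_j\int\alpha(hx)\nabla\chi_L\cdot\mathbf J(u_j)\,dx+\frac CL .
\end{equation}

We evaluate the right side with \eqref{eq:avg}, where $L$ is replaced by $2L$ and $R\ge8L$. Let $y$ be good, $\mathcal U=B_{2R}(y/h)\cap\{\delta<3L\}$ and $\varepsilon>0$. We show that for small $h$ every $u$ in the domain of $A$ satisfies
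\begin{equation}\label{eq:locflux}
\int\omega_{h,y}\nabla\chi_L\cdot\mathbf J(u)\le\Bigl(\frac{C|\nu_0-\nu(y)|}L+\frac CR+\varepsilon\Bigr)R^{1-d}\int_{\mathcal U}|u|^2+\frac1h\int_{\mathcal U}|Au|^2,
\end{equation}
with $C$ independent of $L$, $R$ and $y$.

Suppose that \eqref{eq:locflux} fails along a sequence, and normalize so that $\int_{\mathcal U}|u|^2=1$. By \eqref{eq:cacc} the left side is $O(1+\int_{\mathcal U}|Au|^2)$, so $\int_{\mathcal U}|Au|^2\to0$. A subsequence converges to a solution $u$ of $\mathbb Au=0$ on $B_{3R/2}(0)\cap\{0<x_d<2L+2\}$, with $\int e(u)\lesssim1$ there. By interior $H^2$ bounds, the convergence holds locally in $H^1$ for $x_d>\frac32$. It is therefore enough to bound $\int\omega\nabla\chi_L\cdot\mathbf J(u)$ by the right side of \eqref{eq:locflux} without the terms containing $\varepsilon$ and $h$.

Rotate $k$ into the plane $x_d=0$, by a rotation within $C|\nu_0-\nu(y)|$ of the identity. By the $H^2$ bounds, this changes the integral by at most $C|\nu_0-\nu(y)|L^{-1}R^{1-d}$. Now $k*u$ also solves the half-space equation, so $\operatorname{div}\mathbf J=-\Gamma_t|k*u|^2\le0$.

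No flux passes through $x_d=0$. Indeed, put $v=x_d^{-1/2}k*u$ and take $L^2$ norms over $|x'|<R$. Since $\int x_d\|\nabla v\|^2dx_d<\infty$, we have $\|v\|^2=O(\log(1/x_d))$. Hence the flux, which is at most $x_d\|v\|\|\nabla v\|$, tends to zero along a sequence $x_d\to0$. Testing $\operatorname{div}\mathbf J\le0$ with $\omega(1-\chi_L)$ thus gives
\[
\int\omega\nabla\chi_L\cdot\mathbf J\le\int_{\{x_d<2L\}}|\nabla\omega||\mathbf J|\lesssim R^{-d}.
\]
This proves \eqref{eq:locflux}.

Sum \eqref{eq:locflux} over $u=u_j$, and note that $\sum_j\int_{\mathcal U}|u_j|^2\lesssim R^{d-1}L$. Insert the result into \eqref{eq:flux} and apply Fatou's lemma in $y$, where the integrand is bounded. Letting $\varepsilon\to0$, then $R\to\infty$ and then $L\to\infty$, we obtain
\[
\iint\alpha q\mu_\psi\,\xi\cdot\nu\,d\xi\,d\sigma\le C_k\int\alpha|\nu_0-\nu|\,d\sigma .
\]
Since $\alpha$ is arbitrary, $\int q\mu_\psi(y,\xi)\,\xi\cdot\nu(y)\,d\xi\le C_k|\nu_0-\nu(y)|$ for a.e.\ $y$. This holds simultaneously for countable dense families of kernels on $\R^{d-1}$ and of rotations of $\R^{d-1}\times\{0\}$, and $C_k$ does not depend on the rotation. Let $\nu_0\to\nu(y)$. The functions $|\hat k|^2$ are dense among the non-negative continuous functions of the tangential part of $\xi\in\mathbb S^{d-1}$. So \eqref{eq:reflect} follows.

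\smallskip\noindent\textbf{Step 4: Conclusion.}
Fix $T>0$, and let $\mathcal O_T(z)$ be the part of $\{\Phi_{-T'}z:0\le T'\le T\}$ lying over $\Omega$. By \eqref{eq:transport} and \eqref{eq:reflect}, for a.e.\ $z$ such that $\mathcal O_T(z)$ misses $\supp\psi$,
\[
\mu_\psi(z)\le e^{-\eta T}\mu(\Phi_{-T}z).
\]
Disintegrate $\mathfrak M=\int\mathfrak M_z\,dz$, so that $\mu_\psi(z)=\int\psi^2d\mathfrak M_z$. Let $\psi$ run through a countable family such that each compact subset of any open set $G\subset\Omega\times\R^d$ lies in $\{\psi=1\}$ for some member supported in $G$. We find that $\mathfrak M_z$ gives mass at most $e^{-\eta T}\mu(\Phi_{-T}z)$ to the complement of $\mathcal O_T(z)$. Integrate in $z$ and let $T\to\infty$.

Together with Step 1, this shows that $\mathfrak M$ is concentrated on pairs with $z=\Phi_Tw$ for some $T>0$. As the $z$-marginal is absolutely continuous, we may also require that $z$ is not periodic. This set of pairs is disjoint from its image under $(z,w)\mapsto(w,z)$, which proves the mutual singularity.
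\end{proof}

\section{From local to global asymptotics}\label{sec:global}

\subsection{The regularized determinant}

For $\Im z<0$ put
\[
\ell(z)=i\int_0^\infty g(z-i\tau)\,d\tau=\log\frac z{z+2}+\sum_{k=1}^{2m-1}\frac1k\Bigl(\frac2{z+2}\Bigr)^k .
\]
Then $\ell'=g$, and $\Im\ell(z-i0)=-\pi\one_{\{z<0\}}$ for real $z>-2$, $z\ne0$. For $t>0$ let
\[
F(t,\tau)=i\int_0^\infty\Tr g(A-i\tau')\,d\tau',\qquad F_0(s)=\int_{\R^d}\ell(|\xi|^2-1-is)\,\frac{d\xi}{(2\pi)^d}.
\]
The function $F$ is a continuous logarithm of the regularized determinant $\det_{2m}(1-2(A+2)^{-1})$; see \cite[Chapter 9]{Si}. The usual differentiation formula gives $\partial F=\Tr((\partial A)g(A))$ for the derivative in any parameter. Also $F_0'=-ig_0$ and $\Im F_0(0+)=-\pi L_{0,d}$. Hence the function
\[
E(t,\tau)=\frac1n\Bigl(F(t,\tau)-\int_{\Omega_h}F_0(\Gamma)\,dx\Bigr)
\]
satisfies $E(t,\tau)\to0$ as $\tau\to\infty$, and
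\begin{equation}\label{eq:dE}
\partial_tE=-\frac in\int(\partial_t\Gamma_t)\,\dd,\qquad\partial_\tau E=-\frac in\int\dd .
\end{equation}
Let $N_h$ be the number of negative eigenvalues of $P$, and put $\mathcal R_h=n^{-1}(N_h-L_{0,d}|\Omega_h|)$. Since $P$ is invertible, $\Im E(t,0)\to-\pi\mathcal R_h$ as $t\to0$ for fixed $h$.

\begin{lem}\label{lem:jensen}
There are $O(n)$ non-zero real numbers $a_j$ such that, for $0<s\le\frac1{20}$ and $t=s/M$,
\begin{align}
|\pi\mathcal R_h+\Im E(t,0)|&\le\frac1n\sum_j\arctan\frac s{|a_j|}+Cs,\label{eq:j1}\\
\frac1n\#\{j:|a_j|\le s\}&\lesssim|E(2t,0)-E(t,0)|+s.\label{eq:j2}
\end{align}
\end{lem}

\begin{proof}
The function $\mathcal F(\zeta)=\det_{2m}(1-2(P-\zeta\Lambda+2)^{-1})$ is analytic for $|\zeta|<\frac12$. It is real on the real axis, all its zeros are real, and $\mathcal F(0)\ne0$. For $\zeta=a+is$ with $s>0$, the operator $P-\zeta\Lambda$ equals $A$ with $t=s/M$ and $\tau=0$. So \eqref{eq:b1} and \eqref{eq:layer} give
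\[
|\mathcal F'(\zeta)/\mathcal F(\zeta)|=|\Tr\Lambda g(A)|\lesssim n/s .
\]
Integrating from $\zeta_0=i/20$, we get $\log|\mathcal F(\zeta)/\mathcal F(\zeta_0)|\lesssim n\log(2/|\Im\zeta|)$. By symmetry this holds in both half-discs. The sub-mean value inequality then gives $|\mathcal F(\zeta)|\le e^{Cn}|\mathcal F(\zeta_0)|$ for $|\zeta-\zeta_0|\le\frac14$.

By Jensen's formula, $\mathcal F$ has $O(n)$ zeros $a_j$ in the disc $|\zeta-\zeta_0|\le\frac18$. By the Borel--Carath\'eodory theorem, in the form of \cite[\S3.9, Lemma $\alpha$]{Ti},
\[
\frac{\mathcal F'(\zeta)}{\mathcal F(\zeta)}=\sum_j\frac1{\zeta-a_j}+O(n)\qquad\text{for }|\zeta-\zeta_0|\le\tfrac1{16}.
\]
Note also that $\int(F_0(s\Lambda)-F_0(0+))\,dx=O(sn)$. Integrating from $0$ to $is$ and taking imaginary parts gives \eqref{eq:j1}. Integrating from $is$ to $2is$ and taking real parts gives
\[
\Re\bigl(E(2t,0)-E(t,0)\bigr)=\frac1{2n}\sum_j\log\frac{a_j^2+4s^2}{a_j^2+s^2}+O(s),
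\]
which implies \eqref{eq:j2}.
\end{proof}

\begin{prop}\label{prop:R}
As $h\to0$, $\mathcal R_h$ is bounded. If $\Omega$ is non-periodic, it converges.
\end{prop}

\begin{proof}
We use \eqref{eq:dE}, Proposition~\ref{prop:bulk}, \eqref{eq:Gamma} and \eqref{eq:layer}. For $\tau\le1$ they give
\begin{equation}\label{eq:Et}
|\partial_tE(t,\tau)|\lesssim t^{-1}\quad(t<1),\qquad|\partial_tE(t,\tau)|\lesssim t^{-5/4}\quad(t>1).
\end{equation}
At $t=\infty$ they give
\begin{equation}\label{eq:Etau}
|\partial_\tau E(\infty,\tau)|\lesssim\tau^{-6/7}\quad(\tau\le1),\qquad|\partial_\tau E(\infty,\tau)|\lesssim\tau^{-2}\quad(\tau\ge1).
\end{equation}
For the first bound in \eqref{eq:Etau}, use \eqref{eq:b2} where $\delta<\tau^{-8/7}$ and \eqref{eq:b3} elsewhere. Both integrals in
\begin{equation}\label{eq:path}
E(t,\tau)=-\int_t^\infty\partial_tE(t',\tau)\,dt'-\int_\tau^\infty\partial_\tau E(\infty,\tau')\,d\tau'
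\end{equation}
are therefore bounded uniformly in $h$ and $\tau\in[0,1]$, for fixed $t>0$. Now \eqref{eq:j1} with $s=\frac1{20}$ shows that $\mathcal R_h$ is bounded.

Assume that $\Omega$ is non-periodic. Fix $0<t<\infty$ and put $\Theta_h(\eta)=h(\partial_\tau E)(t,\eta h)$. By \eqref{eq:b1} and \eqref{eq:b3},
\[
|\Theta_h(\eta)|\le C_t\min\{1,\eta^{-1}\}.
\]
We have $-g'(z)=z^{-2}\Psi(z)^2+2m(z+2)^{-1}g(z)$. As in the proof of \eqref{eq:b1}, $\Tr(A+2)^{-1}g(A)=O(h^{-d})$. Since $g_0'$ is bounded, it follows that
\[
\Theta_h'(\eta)=h^d\Tr X^2+O(h).
\]
By Proposition~\ref{prop:prop} and dominated convergence, $\Theta_h(\eta)-\Theta_h(\eta')\to0$ for all $\eta,\eta'>0$. Letting $\eta'\to\infty$ shows that $\Theta_h(\eta)\to0$. A further integration gives $E(t,\eta h)-E(t,0)\to0$ for every $\eta>0$. By a diagonal argument there are $\tau_h\to0$ with $\tau_h/h\to\infty$ such that $E(t,\tau_h)-E(t,0)\to0$.

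Insert $\tau=\tau_h$ into \eqref{eq:path}. By Proposition~\ref{prop:bdry}(i) and (ii), with the majorants \eqref{eq:Et} and \eqref{eq:Etau}, we conclude that $E(t,0)$ has a limit $E_\infty(t)$ as $h\to0$. Moreover,
\[
E_\infty(2t)-E_\infty(t)=-i\int_t^{2t}D(t')\,dt'\to0\qquad\text{as }t\to0 .
\]
By \eqref{eq:j2}, $\limsup_{h\to0}n^{-1}\#\{j:|a_j|\le s\}$ tends to zero with $s$. The sum in \eqref{eq:j1} is at most $\frac\pi2\#\{j:|a_j|\le\sqrt s\}+Cn\sqrt s$. Hence
\[
\lim_{t\to0}\limsup_{h\to0}|\pi\mathcal R_h+\Im E_\infty(t)|=0,
\]
and $\mathcal R_h$ converges.
\end{proof}

\subsection{The remaining part of the potential}\label{sec:V}

\begin{lem}\label{lem:V}
For every $\varepsilon>0$, as $h\to0$,
\[
N(h^{-2}-3\varepsilon h^{-1})-o(n)\le N_h\le N(h^{-2}+3\varepsilon h^{-1})+o(n).
\]
Moreover, $\Tr(h^2H+1)^{-2m}=\Tr(H_h+1)^{-2m}+O(h^{2-d})$.
\end{lem}

\begin{proof}
After rescaling, $h^2H$ becomes $\widetilde H=H_h+Y-c_h$, where $Y=h^2V(hx)\one_{\{\delta\ge1\}}$. Let $K$ be either $H_h$ or $\widetilde H$. On $\{\delta>\frac12\}$ the negative part $W_-$ of its potential is bounded in $L^p$ on unit balls, uniformly in $h$. Kato's inequality gives $-\Delta|u|\le W_-|u|+|(K+1)u|$ there. Apply the interior $L^q$ estimates for subsolutions \cite{St} repeatedly, gaining $1/d$ in $1/q$ each time. We get $|(K+1)^{-m}f(x)|\lesssim\|f\|$ for $\delta(x)\ge1$, and hence
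\begin{equation}\label{eq:diag}
(K+1)^{-2m}(x,x)\lesssim1\qquad\text{for }\delta(x)\ge1 .
\end{equation}
In particular, the eigenfunctions of each operator lie in the form domain of the other.

Put $Y_1=|Y|\one_{\{|Y|>\varepsilon h\}}$. Then $\int Y_1=o(h^{2-d})$, because $V\in L^1$. Let $\Pi$ be a spectral projection of $K$ onto $(-\infty,\lambda)$ with $\lambda\le2$. By \eqref{eq:diag}, $\Tr\Pi Y_1\Pi=o(h^{2-d})$. So $\Pi Y_1\Pi\le\varepsilon h$ on a subspace of codimension $o(n)$ in the range of $\Pi$. On this subspace the two forms differ by at most $3\varepsilon h\|u\|^2$. The variational principle gives both inequalities.

The function $\phi(\lambda)=(1+\lambda)^{-2m}$ is convex. Let $K'$ be the other operator, and let $(u_j)$ be an eigenbasis of $K$ with eigenvalues $\lambda_j$. Jensen's inequality gives
\[
\Tr\phi(K')\ge\Tr\phi(K)-\sum_j|\phi'(\lambda_j)|\int(|Y|+c_h)|u_j|^2\ge\Tr\phi(K)-Ch^{2-d}.
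\]
Here we used \eqref{eq:diag} and $\Tr\phi(K)\lesssim h^{-d}$. For $H_h$ the latter is Lemma~\ref{lem:regular}, whose proof applies to $\widetilde H$ as far as the first bound is concerned. Exchanging $K$ and $K'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $\lambda$, choose $h$ with $h^{-2}\mp3\varepsilon h^{-1}=\lambda$. Then $h^{-d}=\lambda^{d/2}+O(\varepsilon\lambda^{(d-1)/2})$. So Proposition~\ref{prop:R} and Lemma~\ref{lem:V} prove (a). Letting $\varepsilon\to0$, we also see that for non-periodic $\Omega$ the limit
\begin{equation}\label{eq:limit}
\lim_{\lambda\to\infty}\lambda^{-(d-1)/2}\bigl(N(\lambda)-L_{0,d}|\Omega|\lambda^{d/2}\bigr)
\end{equation}
exists.

For $\lambda>0$ put
\[
r_h(\lambda)=\frac1n\bigl(N(\lambda h^{-2})-L_{0,d}|\Omega_h|\lambda^{d/2}\bigr),\qquad r_0(\lambda)=-\frac{L_{0,d-1}}2\lambda^{\frac{d-1}2}\int_{\partial\Omega}b\,d\sigma .
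\]
By (a), $|r_h(\lambda)|\lesssim(h^2+\lambda)^{(d-1)/2}$. Proposition~\ref{prop:bdry}(iii) and Lemma~\ref{lem:V}, with $h$ replaced by $h/\sqrt s$, show that for every $s>0$
\[
\int_0^\infty\frac{r_h(\lambda)\,d\lambda}{(\lambda+s)^{2m+1}}\to\int_0^\infty\frac{r_0(\lambda)\,d\lambda}{(\lambda+s)^{2m+1}} .
\]
The finitely many negative eigenvalues of $H$ contribute only $O(1/n)$ here. The generalized Stieltjes transform is injective, so every weak-$*$ limit point of $r_h$ equals $r_0$. Thus $r_h\to r_0$ weak-$*$ in $L^\infty(0,1)$. Test this with $\gamma(1-\lambda)^{\gamma-1}\in L^1(0,1)$, and use
\[
\gamma\int_0^1(1-\lambda)^{\gamma-1}L_{0,k}\lambda^{k/2}\,d\lambda=L_{\gamma,k}.
\]
This gives (b).

If $\Omega$ is non-periodic, then $r_h(\lambda)$ converges pointwise to $\lambda^{(d-1)/2}$ times the limit \eqref{eq:limit}. That limit must therefore be $r_0(1)$, which is (c).
\end{proof}

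\appendix
\section{The billiard flow in a Lipschitz set}\label{app}

In this appendix $\delta$ is the distance to $\partial\Omega$. For $\xi\in\mathbb S^{d-1}$ and measurable $\phi\ge0$, the area formula for the projection onto $\xi^\perp$ reads
\[
\int_{\partial\Omega}\phi\,|\xi\cdot\nu|\,d\sigma=\int_{\xi^\perp}\sum_{y\in\partial\Omega\cap(x+\R\xi)}\phi(y)\,dx .
\]
Thus almost every line meets $\partial\Omega$ in finitely many points, at each of which $\nu$ exists and $\xi\cdot\nu\ne0$. Such a line meets $\Omega$ in finitely many chords.

The map from the initial point of a chord to its endpoint preserves the finite measure $|\xi\cdot\nu|\,d\sigma\,d\xi$. So does the reflection $\xi\mapsto\xi-2(\xi\cdot\nu)\nu$. Their composition is therefore a measure preserving bijection, up to null sets. By Poincar\'e recurrence, the chord lengths along almost every orbit have infinite sum in both directions. This defines $\Phi_T$ almost everywhere, for all $T\in\R$. The flow preserves $dx\,d\xi$, since this measure is the product of $|\xi\cdot\nu|\,d\sigma\,d\xi$ and arc length along the chords.

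\begin{lem}\label{lem:trace}
Let $\mu\ge0$ on $\Omega\times\mathbb S^{d-1}$ satisfy $\int\mu(x,\xi)\,d\xi\le C$ for a.e.\ $x$, and suppose that $\xi\cdot\nabla_x\mu=-\eta\mu$ on $\{\delta<\varepsilon_0\}$. Then $\mu$ has boundary values along almost every chord, and they are integrable with respect to $|\xi\cdot\nu|\,d\sigma\,d\xi$. If $q$ is continuous, and $\alpha$ is smooth and vanishes on $\{\delta\geq\varepsilon_0/2\}$, then
\begin{equation}\label{eq:kinetic}
\int_\Omega\int(\xi\cdot\nabla\alpha-\eta\alpha)\,q(\xi)\,\mu\,d\xi\,dx=-\int_{\partial\Omega}\int\alpha\,q(\xi)\,\mu\,\xi\cdot\nu\,d\xi\,d\sigma .
\end{equation}
\end{lem}

\begin{proof}
Near the ends of almost every chord, $\mu$ agrees a.e.\ with an exponential function of arc length. This defines the boundary values. The first and last pieces of length $\varepsilon<\varepsilon_0$ of a chord lie in $\{\delta<\varepsilon\}$. Hence the integral of $\mu|\xi\cdot\nu|$ over the endpoints of chords longer than $\varepsilon$ is bounded by
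\[
\frac C\varepsilon\int_{\{\delta<\varepsilon\}}\int\mu\,d\xi\,dx\lesssim1 .
\]
Letting $\varepsilon\to0$ gives the integrability. Formula \eqref{eq:kinetic} follows by integrating along each chord and using the area formula.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ba} M. Baur, Exact Weyl formula for rectifiable Jordan domains. arXiv:2612.01944.
\bibitem{BI} M. Bronstein and V. Ivrii, Sharp spectral asymptotics for operators with irregular coefficients I; V. Ivrii, Part II. \emph{Comm. Partial Differential Equations} 28 (2003).
\bibitem{Br} R. M. Brown, The trace of the heat kernel in Lipschitz domains. \emph{Trans. Amer. Math. Soc.} 339 (1993).
\bibitem{Da} E. B. Davies, The Hardy constant. \emph{Quart. J. Math. Oxford} 46 (1995).
\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}. CRC Press, 1992.
\bibitem{FL2} R. L. Frank and S. Larson, Two-term spectral asymptotics for the Dirichlet Laplacian in a Lipschitz domain. \emph{J. Reine Angew. Math.} 766 (2020).
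\bibitem{FL} R. L. Frank and S. Larson, Semiclassical asymptotics for a class of singular Schr\"odinger operators. arXiv:2010.05417.
\bibitem{FL3} R. L. Frank and S. Larson, Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains. \emph{Invent. Math.} 241 (2025), 999--1079.
\bibitem{GL} P. G\'erard and \'E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem. \emph{Duke Math. J.} 71 (1993).
\bibitem{GMMP} P. G\'erard, P. A. Markowich, N. J. Mauser and F. Poupaud, Homogenization limits and Wigner transforms. \emph{Comm. Pure Appl. Math.} 50 (1997).
\bibitem{HWZ} X. Huang, X. Wang and C. Zhang, Weyl laws for Schr\"odinger operators on compact manifolds with boundary. arXiv:2409.05252.
\bibitem{Iv} V. Ya. Ivrii, Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary. \emph{Funct. Anal. Appl.} 14 (1980), 98--106.
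\bibitem{Ke} L. Kersten, Weighted heat traces of the Dirichlet Laplacian on Lipschitz domains. arXiv:2609.16746.
\bibitem{Kr} D. Krej\v{c}i\v{r}\'ik, Spectral geometry: old questions and new answers. arXiv:2609.28602.
\bibitem{NS} Yu. Netrusov and Yu. Safarov, Weyl asymptotic formula for the Laplacian on domains with rough boundaries. \emph{Comm. Math. Phys.} 253 (2005).
\bibitem{PV} B. Perthame and L. Vega, Morrey--Campanato estimates for Helmholtz equations. \emph{J. Funct. Anal.} 164 (1999); Energy concentration and Sommerfeld condition for Helmholtz equation with variable index at infinity. \emph{Geom. Funct. Anal.} 17 (2008).
\bibitem{Se} R. Seeley, A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$. \emph{Adv. Math.} 29 (1978); An estimate near the boundary for the spectral function of the Laplace operator. \emph{Amer. J. Math.} 102 (1980).
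\bibitem{Si} B. Simon, \emph{Trace ideals and their applications}. 2nd ed., Amer. Math. Soc., 2005.
\bibitem{Sj} J. Sj\"ostrand, Asymptotic distribution of eigenfrequencies for damped wave equations. \emph{Publ. Res. Inst. Math. Sci.} 36 (2000).
\bibitem{St} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus. \emph{Ann. Inst. Fourier} 15 (1965).
\bibitem{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}. 2nd ed., Oxford Univ. Press, 1986.
\bibitem{Va} D. G. Vasil'ev, Two-term asymptotic behavior of the spectrum of a boundary value problem in the case of a piecewise smooth boundary. \emph{Dokl. Akad. Nauk SSSR} 286 (1986), 1043--1046.
\end{thebibliography}
\end{document}
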